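\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\B}{\mathcal B}\newcommand{\St}{\mathcal S}
\newcommand{\G}{\mathcal G}\newcommand{\Rm}{\mathcal R}\newcommand{\W}{\mathcal W}
\newcommand{\en}{\mathsf e}\newcommand{\p}{\partial}\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}\newcommand{\de}{\delta}\newcommand{\si}{\sigma}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2.}}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\cum}{cum}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\title{The magnetization ripple as a scaling limit\\ of three-dimensional micromagnetics}
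\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ignat and Otto proposed, on formal grounds, a singular nonlocal stochastic PDE for the magnetization ripple. We derive it from the full three-dimensional micromagnetic energy of a polycrystalline film. The film and the law of its grains are fixed, and the anisotropy $Q$ and the applied field $h\gtrsim Q^{8/5}$ tend to zero. We estimate global minimizers uniformly in the lateral size of the film, and prove the classical prediction $Qh^{-3/8}$ for the ripple angle, with its sharp constant when $h\gg Q^{8/5}$. For $h\sim Q^{8/5}$, and at any noise strength, the rescaled minimizers converge in law to the ground state of the renormalized reduced energy on a torus. For films of diverging size they converge along subsequences to ground states on the plane. Without reflection symmetry, the limit contains a constant torque that is absent from the formal derivation.
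\end{abstract}
\noindent{\scriptsize\textbf{Keywords:} micromagnetics, singular stochastic PDE, weak universality, quenched disorder.\\
\textbf{MSC:} 35R60, 49J45, 60H17, 82D40.}

\tableofcontents

\section{Introduction}

A ferromagnetic film made of small, randomly oriented grains is not uniformly magnetized, even in an applied field. Its magnetization wiggles around the mean direction in long streaks, each much wider than a grain. This is the magnetization ripple. The classical theory of Hoffmann \cite{Hof} and Harte \cite{Har} starts from the linearized torque balance. It predicts a ripple angle proportional to $Qh^{-3/8}$, where $Q$ is the strength of the crystalline anisotropy and $h$ that of the field.

Following \cite{SSWMO}, Ignat and Otto \cite[Section 2]{IO} argued heuristically that the rescaled transversal magnetization $u$ minimizes
\begin{equation}\label{red}
\int(\p_1u)^2+\big(|\p_1|^{-\frac12}(\p_2u-\p_1\tfrac12u^2)\big)^2+u^2-2\si\xi u ,
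\end{equation}
where $\xi$ is planar white noise. They dropped the term $u^2$, passed to the unit torus, and solved the singular Euler--Lagrange equation for small $\si$. In the same setting Ignat, Otto, Ried and Tsatsoulis \cite{IORT} renormalized the energy and found minimizers for all $\si$. They also showed that the law of the functional does not depend on how $\xi$ is approximated. Both works take the reduced model as given. Without disorder, it was obtained from micromagnetics as a $\Gamma$-limit in \cite{COS}. Stochastic homogenization, as in \cite{DDI}, treats the order at which the random anisotropy averages out. To our knowledge it has remained open whether the ground states of a polycrystalline film are described by \eqref{red}, or even by the linear theory.

We prove that they are. The result is a weak universality theorem in the sense of Hairer and Quastel \cite{HQ}: a microscopic model with a small coupling constant is observed on large scales, and a singular SPDE emerges. Here the microscopic objects are global minimizers of a nonconvex energy on maps from a slab into $\mathbb S^2$.

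There are two obstacles. First, the ripple is decided by a vanishing fraction of the energy. For $h\sim Q^{8/5}$ the grains excite a three-dimensional response of energy density $Q^2$, while \eqref{red} lives at order $Q^{12/5}$. The total energy in one ripple cell is comparable to that of a vortex, so neither a small-angle expansion nor a thin-film ansatz can be assumed. Second, a large film contains regions where the effective noise is very strong. For this reason the removal of the periodic cell is left open in \cite{IO}.

Our proof has a deterministic and a stochastic part. The deterministic part rests on the constraint $|m|=1$, used twice. We subtract from $m$ the exact linear response of the three-dimensional film, in the spirit of \cite{DD}. The constraint then gives an exact expansion of the energy in which the singular terms are at most quadratic in the remainder. The dangerous one is an indefinite quadratic form whose coefficient is not uniformly bounded. We split this coefficient into a small part and a smooth part, on a scale that varies with the position (compare \cite{GH}). On the smooth part the constraint turns the quadratic form into a linear one, which the stray field and the applied field control. The stochastic part estimates linear and quadratic functionals of the grains. We use cumulants for this, as Hairer and Shen \cite{HS} do for the KPZ equation.

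\section{The model and its scales}\label{s:model}

\textbf{The energy.} Our unit of length is half the thickness. The film is $\Omega=\T\times I$, where $I=(-1,1)$ and $\T$ is a rectangular two-dimensional torus, which may be arbitrarily large. A prime denotes in-plane components, and a bar denotes the average over $x_3\in I$. For $g\in L^2(\Omega;\R^3)$, the stray field $\nabla\phi_g$ is the $L^2(\T\times\R)$-projection of $-g1_\Omega$ onto gradients. Given the exchange length $d>0$ and the applied field $he_1$, $h>0$, put
\[
\en(g)=h|g|^2+d^2|\nabla g|^2,\qquad \St(g)=\int_{\T\times\R}|\nabla\phi_g|^2,\qquad \B(g)=\int_\Omega\en(g)+\St(g).
\]
The same letters denote the associated bilinear forms. Up to a constant, the micromagnetic energy of $m\in H^1(\Omega;\mathbb S^2)$ is
\begin{equation}\label{E}
E(m)=\B(m-e_1)-Q\int_\Omega A(x)\cdot f(m).
\end{equation}
Here $f$ is a fixed smooth map from $\mathbb S^2$ to a Euclidean space, and $A$ is a random field with values in that space. Uniaxial grains with easy axis $\nu(x)$ correspond to $f(m)=m\otimes m$ and $A=\nu\otimes\nu-\frac13\mathrm{Id}$. Cubic grains are covered as well. Extending $f$ homogeneously of degree zero near the sphere, we write, for $m=e_1+n\in\mathbb S^2$,
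\[
A\cdot f(m)=A\cdot f(e_1)+2\zeta\cdot n+A\cdot r(n).
\]
Here $\zeta=(0,\zeta_2,\zeta_3)$ is linear in $A$, and $r\in C_c^\infty(\R^3)$ satisfies $r(n)=q(n,n)+O(|n|^3)$ for a symmetric bilinear map $q$.

\textbf{The grains.} For every torus $\T$ we are given a measurable random field $A$ with the following properties.
\begin{enumerate}
\item[(A1)] $|A|\le1$, $\E A=0$, and $A$ is stationary, i.e.\ its law is invariant under horizontal shifts.
\item[(A2)] For each $j$, the joint cumulants of the components of $A(x^1),\dots,A(x^j)$ are bounded by $C_j\exp(-\operatorname{diam}\{x^1,\dots,x^j\}/C_j)$, with $C_j$ independent of $\T$.
\item[(A3)] As both periods of $\T$ tend to infinity, the covariance of $A$ converges pointwise, and $s^2:=\lim\int_\T\E[\bar\zeta_2(x')\bar\zeta_2(0)]\,dx'>0$.
\end{enumerate}
The standard example is a Poisson--Voronoi tessellation with independent uniformly distributed easy axes. There (A2) holds because, up to a probability exponentially small in $\tau$, $A(x)$ is determined by the marked points within distance $\tau$ of $x$.

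A \emph{ground state} is a random field $m$ that almost surely minimizes $E$ and is jointly stationary with $A$. Any measurable choice of minimizers becomes one after an independent uniform shift. We write $\av X$ for the expectation of the spatial average of $X$, and
\[
\|X\|_p=\av{|X|^p}^{1/p},\qquad B(g)=\E\,\B(g)/|\Omega| .
\]

\textbf{The scales.} As in \cite{IO}, the amplitude, the two lengths and the reduced noise strength are
\begin{equation}\label{scales}
\de=d^{\frac12}h^{\frac14},\qquad \ell_1=d^2\de^{-2},\qquad \ell_2=d^2\de^{-3},\qquad \si=sQ\de^{-\frac52}.
\end{equation}
Thus $h=\de^2/\ell_1\sim\de^4$ and $Q\sim\si\de^{5/2}$, and the unit of energy density is $h\de^2\sim\de^6$. The periods of $\T$ are $L_1\ell_1$ and $L_2\ell_2$, with any $L_1,L_2\ge1$.

Fields with subscript $\de$ are functions of the rescaled variables $(x_1/\ell_1,x_2/\ell_2)$, on the torus with periods $L_1,L_2$. Their derivatives and integrals refer to these variables. Physical wave vectors are called $k$ and rescaled ones $\ka$, so that $\ell_1|k|=|\ka|_\de:=(\ka_1^2+\de^2\ka_2^2)^{1/2}$. The rescaled noise and magnetization are
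\[
\xi_\de=s^{-1}\sqrt{\ell_1\ell_2}\;\bar\zeta_2,\qquad u_\de=\bar m_2/\de .
\]
Throughout, $h$ is small and $\si\le\bar\si$ for an arbitrary fixed $\bar\si<\infty$. Constants in $\lesssim$ and $\sim$ may depend on $d,f,s,C_j,\bar\si$ and on exponents, but not on $h,Q,L_1,L_2$.

\section{Main results}\label{s:main}

The \emph{linear response} $V$ is the minimizer of $\B(V)-2Q\int\zeta\cdot V$ among all $V\in H^1(\Omega;\R^3)$ with $V_1=0$. We put $\Phi=\phi_V$. Our first result compares ground states with $e_1+V$.

\begin{thm}\label{T1}
For every $\bar\si$ there is $h_0>0$ such that, for $h\le h_0$, $0<\si\le\bar\si$ and all $L_1,L_2\ge1$, every ground state satisfies
\begin{equation}\label{main}
B(m-e_1-V)\lesssim\si^4\de^6 .
\end{equation}
In particular $\|m-e_1-V\|_2\lesssim\si^2\de$. Moreover, $\|m_2\|_2\sim Qh^{-3/8}$. If $h\to0$, $\si\to0$ and $L_1,L_2\to\infty$, at any relative rates, then
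\begin{equation}\label{hoff}
\av{m_2^2}=(1+o(1))\,\frac{\Gamma(3/4)^2}{4\pi^{3/2}}\;\frac{s^2Q^2}{d^{3/2}h^{3/4}} .
\end{equation}
\end{thm}

So the linear theory is asymptotically exact for $Q^{8/5}\ll h\ll1$. We turn to the nonlinear regime $h\sim Q^{8/5}$, where $\de\sim Q^{2/5}$, $\ell_1\sim Q^{-4/5}$ and $\ell_2\sim Q^{-6/5}$.

Let $\Lambda$ be a torus or $\R^2$, and let $\xi$ be white noise on $\Lambda$. With $N(\ka)=|\ka_1|(1+\ka_1^2)+\ka_2^2$, define continuous Gaussian fields by
\[
v(\ka)=\si\frac{|\ka_1|}{N(\ka)}\xi(\ka),\qquad \psi(\ka)=\si\frac{i\ka_2}{N(\ka)}1_{\ka_1\ne0}\,\xi(\ka).
\]
On a torus, the zero mode of $v$ is $\si$ times that of $\xi$. Then $v$ solves the linearized equation of \eqref{red}, and $\p_1\psi=R\p_2v$, where $R=\p_1/|\p_1|$. Let $F$ be the Wick product of $v$ and $\p_1\psi$. It is the counterpart of the off-line product of \cite{IO}. We write $J=(1-\p_1^2)^{1/2}$ and $H_1^\alpha=J^{-\alpha}L^2$.

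We add to \eqref{red} a term $-2\si^2b\int u$, with a constant $b$, and substitute $u=v+w$. After discarding terms that do not depend on $w$, this gives, as in \cite{IORT},
\[
E_{ren}(w)=\int(\p_1w)^2+w^2+(|\p_1|^{-\frac12}\eta)^2-2\psi w\p_1w+2(F-\si^2b)w,\qquad \eta:=\p_2w-\p_1\tfrac12u^2 .
\]
On a torus its domain is the Hilbert space $\W=\{w\in H^1_1:\p_2w\in|\p_1|^{1/2}L^2\}$. On the plane only energy differences make sense. Consider perturbations
\begin{equation}\label{adm}
\varphi=c+\p_1\chi,\qquad\chi\in C_c^\infty(\Lambda),\quad c\in\R,\quad c=0\text{ if }\Lambda=\R^2 .
\end{equation}
On the plane these are exactly the test functions of finite stray-field energy. Adding $\varphi$ to $w$ changes $\eta$ by $\p_1\rho$, where $\rho=\p_2\chi-u\varphi-\frac12\varphi^2$. With $G=R\eta$, it changes $E_{ren}$ by
\begin{align}\label{Delta}
\Delta(\varphi)=\int&\;2\p_1w\,\p_1\varphi+(\p_1\varphi)^2+2w\varphi+\varphi^2-2G\rho+(|\p_1|^{\frac12}\rho)^2\nonumber\\
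&-\psi\,\p_1(2w\varphi+\varphi^2)+2(F-\si^2b)\varphi .
\end{align}

\begin{defn}
A \emph{ripple} on $\Lambda$ is a random function $u=v+w$ with the following properties.
\begin{enumerate}
\item[1)] $\eta=|\p_1|^{1/2}H$ for some $H$ such that $(\xi,w,H)$ is stationary and $\|Jw\|_2+\|H\|_2<\infty$.
\item[2)] Almost surely, $\Delta(\varphi)\ge0$ for all $\varphi$ in \eqref{adm}, where $G=R|\p_1|^{1/2}H$.
\end{enumerate}
\end{defn}

Here $G\in H^{-1/2}_{1,loc}$ and $\rho\in H_1^{1/2}$, so that \eqref{Delta} is well defined. The first variation shows that a ripple solves
\[
\p_1\big((1-\p_1^2)w+F+w\,\p_1\psi+uG\big)=\p_2G .
\]
This is the $x_1$-derivative of the renormalized equation of \cite{IO}, with the zero-order term kept.

\begin{thm}\label{T2}
There is a constant $b$, depending only on $d$, $f$ and the limiting covariance of $A$, such that the following holds. Fix any $\si>0$, let $h\to0$, and take arbitrary ground states of \eqref{E}.
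\begin{enumerate}
\item[i)] Let $L_1,L_2$ be fixed, and let $\Lambda$ be the torus with these periods. Almost surely $E_{ren}$ has a unique minimizer $w\in\W$, and $(\xi_\de,u_\de)$ converges in law to $(\xi,v+w)$ in $\mathcal D'\times L^2$.
\item[ii)] Let $L_1,L_2\to\infty$ at any rate. Every sequence has a subsequence along which $(\xi_\de,u_\de)$ converges in law in $\mathcal D'\times L^2_{loc}$. Every limit is of the form $(\xi,u)$, where $u$ is a ripple on $\R^2$ with $\|Jw\|_2+\|H\|_2\lesssim\si^2$.
\end{enumerate}
In both cases $\de^{-1}(m-e_1)-u_\de e_2\to0$ in probability in $L^2_{loc}(\Lambda\times I)$, in the rescaled variables.
\end{thm}

We stress what is not claimed. On the plane we do not prove uniqueness of the limit. We do not treat fields $h\ll Q^{8/5}$, nor metastable states.

The constant $b$ is a mean torque of second order in $Q$:
\begin{equation}\label{b}
b=\frac{d^2}{s^2}\lim_{h\to0}Q^{-2}\av{QA\cdot q(V,e_2)-V_2\,\p_1\Phi}.
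\end{equation}
It vanishes if the law of $A(x)\cdot f(m)$ is invariant under the joint reflection of $x_2$ and $m_2$, since the average in \eqref{b} is odd under it. This is the case for Poisson--Voronoi grains with uniform axes. It does not vanish in general. Take $A$ scalar and $f=2m_1m_2+\lambda(m_2^2-m_1^2)$. Then $V$ does not depend on $\lambda$, and $q(V,e_2)=2\lambda V_2$. So $b$ is affine in $\lambda$, with slope a positive multiple of $\lim Q^{-2}B(V)$, which is positive because $s>0$. On the plane, $b$ drops out of \eqref{Delta}.

The proofs use three lemmas on the linear response. Let
\[
\omega(k)=h+d^2|k|^2+k_2^2/|k|,\qquad\omega(0)=h .
\]
In terms of Fourier series in $x'$, the leading parts of $V$ and $\Phi$ and the corresponding errors are
\[
V_0(k)=\frac{Q\,1_{|k|\le1}}{\omega(k)}\bar\zeta_2(k),\quad \Psi(k)=\frac{ik_2}{|k|}1_{k_1\neq0}V_0(k),\quad U=V-V_0e_2,\quad \Theta=P\Phi-\Psi,
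\]
where $P$ removes the modes with $k_1=0$. Let $\G=(h-d^2\Delta)^{-1}$ with Neumann conditions, so that $\int X\cdot g=\int\en(\G X,g)$.

\begin{lem}\label{L1}
For all $p<\infty$,
\[
\|V\|_p+\|V_0\|_p\lesssim\si\de,\qquad \|U\|_p+\|\Theta\|_p+\|\nabla V\|_p\lesssim Q,\qquad \|\en(\G A)\|_p\lesssim\log\tfrac1\de .
\]
\end{lem}

The next lemma concerns the terms that survive in the limit. Put
\[
v_\de=V_0/\de,\qquad\psi_\de=\Psi/\de^2,\qquad F_\de=v_\de\p_1\psi_\de-\E[v_\de\p_1\psi_\de].
\]

\begin{lem}\label{L2}
For all $p<\infty$,
\[
\|J^{\frac58}v_\de\|_2\lesssim\si,\qquad \||\p_1|^{\frac12}v_\de^2\|_2+\|J^{-1}F_\de\|_2\lesssim\si^2,\qquad \E\|(v_\de,\psi_\de)\|^p_{C^{1/10}(K)}\lesssim_K\si^p
\]
for every box $K$. In both cases of Theorem \ref{T2}, $(\xi_\de,v_\de,\psi_\de,F_\de)$ converges in law to $(\xi,v,\psi,F)$ in the sense of distributions.
\end{lem}

All other products contribute only through their mean. Define vector fields $X$, $M=M(x_3)$ and $Y$ by
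\[
X=QA\cdot q(V,\cdot)-V\p_1\Phi,\qquad M=\E X,\qquad X=M-h\de F_\de e_2-Y .
\]

\begin{lem}\label{L3}
We have $\av{\en(\G Y)}\lesssim\si^4\de^7\log\frac1\de$ and $\|M\|_2\lesssim Q^2$. The limit of $Q^{-2}\bar M_2$ in \eqref{b} exists, uniformly in $L_1,L_2\ge1$, and depends only on $d$, $f$ and the limiting covariance.
\end{lem}

\emph{Outline of the paper.} Section \ref{s:lin} contains the deterministic analysis of the stray field and of $V$. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{s:proof}, and Lemmas \ref{L1}--\ref{L3} in Section \ref{s:sto}. The appendix collects what we need about $E_{ren}$ on a torus.

\section{The stray field and the linear response}\label{s:lin}

Fix $k$, and write $\St_k$ and $\B_k$ for the forms acting on the $k$-th Fourier coefficient, which is a function on $I$. Solving $-\Delta\phi_g=\nabla\cdot(g1_\Omega)$ gives
\begin{equation}\label{pot}
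\phi_g(z)=\frac12\int_Ie^{-|k||z-y|}\Big(\frac{ik\cdot g'(y)}{|k|}-\sgn(z-y)g_3(y)\Big)dy,
\end{equation}
with $k/|k|=0$ for $k=0$. We also have $\St(g,\tilde g)=-\int_\Omega\nabla\phi_g\cdot\tilde g$ and $\St(g)\le\int|g|^2$. Let
\[
\gamma(k)=\frac14\iint_{I^2}e^{-|k||z-y|}\,dz\,dy,\qquad\text{so that}\quad \gamma\le1,\quad\gamma\sim(1+|k|)^{-1},\quad1-\gamma\lesssim|k| .
\]
If $g$ does not depend on $x_3$, then \eqref{pot} yields
\begin{equation}\label{const}
\St_k(g)=2\gamma\frac{|k\cdot g'|^2}{|k|}+2(1-|k|\gamma)|g_3|^2,\qquad\bar\phi_{g}=\gamma\frac{ik\cdot g'}{|k|}.
\end{equation}
For general $g$ put $g^\circ=g-(\bar g',0)$. By Poincar\'e's inequality, $\St_k(\bar g)\le2\St_k(g)+2\int_I|g-\bar g|^2\lesssim\B_k(g)$. Hence
\begin{equation}\label{coer}
\B_k(g)\gtrsim(h+|k|^2)\|g\|_{L^2(I)}^2+\|g^\circ\|^2_{H^1(I)}+\gamma\frac{|k\cdot\bar g'|^2}{|k|}.
\end{equation}
Finally, we read off from \eqref{pot} that, pointwise on $I$,
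\begin{equation}\label{pt}
|\phi_g|\lesssim\|g\|_{L^2(I)},\qquad|\nabla\phi_g|\lesssim\|g\|_{L^\infty(I)},\qquad\Big|\phi_{\bar g'}-\frac{ik\cdot\bar g'}{|k|}\Big|+|\nabla\phi_{\bar g'}|\lesssim|k\cdot\bar g'| .
\end{equation}

\begin{lem}\label{L4}
For each field in the table, the linear map that sends $QA(k)\in L^2(I)$ to its $k$-th Fourier coefficient in $L^\infty(I)$ has norm at most a constant times the entry.
\[
\begin{array}{l|cccc}
&V_0&\nabla V_0,\ \Delta V_0,\ U,\ \Theta,\ \nabla\Phi&\p_1\Theta&\p_1\Psi\\\hline
|k|\le1&\omega^{-1}&\omega^{-1/2}&1&\omega^{-1/4}\\
|k|>1&0&|k|^{-3/2}&|k|^{-3/2}&0
\end{array}
\]
\end{lem}

\begin{proof}
By homogeneity let $Q=1$ and $\|A(k)\|_{L^2(I)}=1$. Write $g=V(k)=ce_2+g^\circ$. Then $\B_k(g,\tilde g)=(\zeta,\tilde g)_{L^2(I)}$ whenever $\tilde g_1=0$.

\step1{High frequencies} For $|k|>1$, testing with $g$ gives $\|g\|_{L^2}\lesssim|k|^{-2}$ and $\|g\|_{H^1}\lesssim|k|^{-1}$. Hence $\|g\|_{L^\infty}\lesssim|k|^{-3/2}$, and \eqref{pt} gives the second row.

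\step2{Low frequencies} For $|k|\le1$ we have $|k|^2\lesssim\omega\lesssim1$ and $k_2^2\le|k|\omega$. Testing with $g$ and using \eqref{coer} gives $|c|\lesssim\omega^{-1}$. Only the stray field couples $e_2$ and $g^\circ$, and $|\St_k(e_2,g^\circ)|\lesssim|k_2|\|g^\circ\|_{L^2}$ by \eqref{pt}. Testing with $g^\circ$ therefore gives
\[
\|g^\circ\|_{H^1}\lesssim1+|k_2|/\omega\lesssim\omega^{-1/2}.
\]
Testing with $e_2$ and using \eqref{const} gives
\[
|\omega c-\bar\zeta_2|\lesssim k_2^2|c|+|k_2|\|g^\circ\|_{L^2}\lesssim|k| .
\]
This proves the bound on $U$. By \eqref{pt},
\[
|\Theta|+|\nabla\Phi|\lesssim|k_2||c|+|c-\bar\zeta_2/\omega|+\|g^\circ\|_{H^1}\lesssim\omega^{-1/2}.
\]
The other entries follow from $|k|\lesssim\omega^{1/2}$ and $|k_2|\lesssim\omega^{3/4}$.
\end{proof}

By Young's inequality, $\omega\gtrsim h+k_1^2+|k_2|^{4/3}$. The dual lattice of $\T$ has spacings $\lesssim h^{1/2}$ and $\lesssim h^{3/4}$, so this lower bound varies by a bounded factor on each of its cells. Comparing sums with integrals, we find for $\eps\le1$
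\begin{equation}\label{sums}
\frac1{|\T|}\sum_{|k|\le1}\frac1{\omega^2}\lesssim\de^{-3},\qquad\frac1{|\T|}\sum_{|k|\le\eps}\frac1\omega\lesssim(\eps+\de^2)^{\frac13},\qquad\frac1{|\T|}\sum_{|k|\le1}\frac1{h+|k|^2}\lesssim\log\frac1\de .
\end{equation}

\section{Proof of the main results: Theorems \ref{T1} and \ref{T2}}\label{s:proof}

For any configuration $m$ we write $n=m-e_1$ and $W=n-V$. Both theorems rest on the following expansion, which requires no smallness of $n$.

\begin{prop}\label{P}
There are a random number $E_0$ and a stationary field $\Xi\ge0$, both depending only on $A$, with $\av\Xi\lesssim\si^4\de^6$, such that for all $m\in H^1(\Omega;\mathbb S^2)$
\begin{equation}\label{exp}
E(m)=E_0+\B(W)+\int_\Omega\big(-2\Psi\,W\cdot\p_1W+2h\de F_\de W_2-2M\cdot W+\Rm\big).
\end{equation}
Here $\Rm(x)$ depends on $m$ only through $W(x)$ and $\nabla W(x)$, and
\begin{equation}\label{rem}
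|\Rm|\lesssim\de^{1/4}(\en(W)+\Xi).
\end{equation}
\end{prop}

We prove it in Section \ref{s:P}. We shall also use the rescaled fields
\[
w_\de=\frac{\bar W_2}\de,\qquad y_\de=\frac{\bar W_1}{\de^2},\qquad\eta_\de=\p_2w_\de+\p_1y_\de,\qquad H_\de(\ka)=\Big(\frac\gamma{|\ka|_\de}\Big)^{\frac12}\eta_\de(\ka),
\]
with $H_\de(0)=0$. Since $\nabla'\cdot\bar W'=h\eta_\de$, \eqref{coer} gives
\begin{equation}\label{2d}
\de^6\big(\|Jw_\de\|_2^2+\|H_\de\|_2^2\big)+\|W^\circ\|_2^2\lesssim B(W).
\end{equation}
Since $|\ka|_\de/\gamma\lesssim1+|\ka|_\de^2$, we can write
\begin{equation}\label{eta}
\eta_\de=\eta^0+\p_1\eta^1+\de\p_2\eta^2\qquad\text{with}\quad\|\eta^i\|_2\lesssim\|H_\de\|_2 .
\end{equation}
For a function $g$ of the rescaled variables, \eqref{const} gives
\begin{equation}\label{Se1}
\St(\de^2ge_1)\le2\ell_1\ell_2\,h\de^2\int(|\p_1|^{\frac12}g)^2 .
\end{equation}

\subsection{Uniform bounds. Proof of Theorem \ref{T1}}

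In Steps 2 and 3, $m$ is any random configuration with $B(W)<\infty$.

\step1{Splitting the coefficient} We construct a random function $\theta$ of the rescaled variables with
\begin{equation}\label{theta}
|\psi_\de-\theta|\le\tfrac14\ \text{ everywhere},\qquad\|\theta\|_p+\|\nabla\theta\|_p\lesssim\si^2 .
\end{equation}
Take a partition of unity $\{\chi_j\}$ whose supports have bounded diameter and overlap, and whose gradients are bounded. Let $a_j$ be the $C^{1/10}$-norm of $\psi_\de$ on the unit neighbourhood of $\operatorname{supp}\chi_j$. If $a_j\le\frac14$, put $\theta_j=0$. Otherwise let $\theta_j$ be the mollification of $\psi_\de$ at radius $(4a_j)^{-10}$. On $\operatorname{supp}\chi_j$ we then have $|\psi_\de-\theta_j|\le\frac14$ and $|\theta_j|+|\nabla\theta_j|\lesssim a_j^{11}$. By Lemma \ref{L2}, $\theta=\sum_j\chi_j\theta_j$ satisfies \eqref{theta}.

\step2{The quadratic term} Since $\de^2=dh^{1/2}$, we have $2\de^2|\psi_\de-\theta||W||\p_1W|\le\frac14\en(W)$. The remaining part of $-2\av{\Psi W\cdot\p_1W}$ equals $h\av{\p_1\theta\,|W|^2}$, where $\p_1\theta$ is the rescaled derivative. The constraint $|e_1+V+W|=1$ reads
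\[
|W|^2=-2W_1-2V\cdot W-|V|^2 .
\]
Integrating by parts, we obtain
\[
\av{\p_1\theta\,|W|^2}=2\de^2\big(\av{\theta\eta_\de}+\av{\p_2\theta\,w_\de}\big)-\av{\p_1\theta\,(2V\cdot W+|V|^2)},
\]
which is affine in $W$. By \eqref{2d}, \eqref{eta}, \eqref{theta} and Lemma \ref{L1},
\[
2|\av{\Psi W\cdot\p_1W}|\le\tfrac14B(W)+C\si^2\de^3B(W)^{\frac12}+C\si^4\de^6 .
\]

\step3{The linear terms} By Lemmas \ref{L2} and \ref{L3},
\[
h\de|\av{F_\de W_2}|+|\av{M\cdot W}|\le h\de^2\|J^{-1}F_\de\|_2\|Jw_\de\|_2+\|M\|_2\|W\|_2\lesssim\si^2\de^3B(W)^{\frac12}.
\]
Together with Step 2 and Proposition \ref{P}, this shows that for small $h$
\begin{equation}\label{two}
\Big|\frac{\E[E(m)-E_0]}{|\Omega|}-B(W)\Big|\le\frac12B(W)+C\si^4\de^6 .
\end{equation}

\step4{A competitor} Let $m^*=(e_1+V)/|e_1+V|$. Its remainder $W^*$ satisfies
\[
|W^*|\lesssim|V|^2,\qquad|\nabla W^*|\lesssim|V||\nabla V|,\qquad|W^*+\tfrac12V_0^2e_1|\lesssim|V|^3+|U|(|V|+|V_0|).
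\]
By Lemma \ref{L1}, $\av{\en(W^*)}\lesssim\si^4\de^7$ and $\|W^*+\frac12V_0^2e_1\|_2^2\lesssim\si^4\de^6$. By \eqref{Se1} and Lemma \ref{L2}, $\E\,\St(V_0^2e_1)\lesssim\si^4\de^6|\Omega|$. Hence $B(W^*)\lesssim\si^4\de^6$.

A ground state has $B(W)<\infty$, because $E(m)\le E(e_1)$. Applying \eqref{two} to $m$ and to $m^*$, and using $E(m)\le E(m^*)$, we obtain \eqref{main}.

\step5{The amplitude} By \eqref{main} and Lemma \ref{L1},
\[
\|m_2-\de v_\de\|_2\lesssim\si\de(\si+\de^{3/2}),
\]
which gives $\|m_2\|_2\lesssim\si\de$. The spectral density of $\xi_\de$ is bounded and tends to $1$ locally uniformly, by (A2) and (A3). The multiplier of $v_\de$ is given in \eqref{mult} below. For $L_1,L_2\to\infty$, dominated convergence gives
\[
\frac{\|v_\de\|_2^2}{\si^2}\to\int_{\R^2}\frac{\ka_1^2}{N^2}\frac{d\ka}{4\pi^2}=\frac1{4\pi}\int_0^\infty\frac{\tau^{1/2}\,d\tau}{(1+\tau^2)^{3/2}}=\frac{\Gamma(3/4)^2}{4\pi^{3/2}} .
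\]
Since $\si^2\de^2=s^2Q^2d^{-3/2}h^{-3/4}$, this proves \eqref{hoff}.

For the lower bound at general $\si$, let $\Pi$ project onto $\{\lambda\le|\ka_1|\le2\lambda,\ |\ka_2|\le\lambda^{3/2}\}$, with $\lambda\ge2\pi$. For $h$ small depending on $\lambda$, we have $\|\Pi v_\de\|_2\gtrsim\si\lambda^{-3/4}$. On the other hand, $\|\Pi w_\de\|_2\lesssim\si^2\lambda^{-1}$ and $\|U\|_2/\de\lesssim\si\de^{3/2}$. Fixing $\lambda$ large in terms of $\bar\si$, we get $\|m_2\|_2\ge\de\|\Pi u_\de\|_2\gtrsim\si\de$. \qed

\subsection{The scaling limit. Proof of Theorem \ref{T2}}

Now $\si$ is fixed, and $O(\cdot)$ and $o(\cdot)$ are meant in probability. We regard the rescaled fields as periodic fields on $\R^2$. For a stationary field $g$ and a test function $\chi$, the spectral representation gives
\begin{equation}\label{loc}
\E\Big|\int\chi g\Big|^2\le\sup|\hat\chi|^2\,\|g\|_2^2,\qquad\E\|\chi g\|^2_{H_1^\alpha}\lesssim_\chi\|J^\alpha g\|_2^2 .
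\end{equation}
For a box $K$ in the rescaled variables and a field $g$ on $\Omega$, let $|g|_K^2=\int_K\overline{|g|^2}$. Gradients of fields on $\Omega$ remain physical gradients. By Theorem \ref{T1}, \eqref{2d} and Lemma \ref{L1},
\begin{equation}\label{sizes}
|n|_K=O(\de),\quad|\nabla n|_K+|n^\circ|_K=O(\de^{\frac52}),\quad|\en(W)^{\frac12}|_K+|W^\circ|_K+|\nabla\phi_W|_K=O(\de^3).
\end{equation}

\step1{The longitudinal component} We claim that
\begin{equation}\label{n1}
|n_1|_K=O(\de^{3/2}).
\end{equation}
Since $|n|\le2$, we have $|n_1|=\frac12|n|^2\lesssim|V|^2+|\bar W|^2+|W-\bar W|$. The first and last terms contribute $O(\de^2)$. For the middle one we apply Ladyzhenskaya's inequality in the physical variables, with a cutoff whose gradient is $\lesssim\ell_1^{-1}\sim h^{1/2}$. For a larger box $K'$ it gives
\[
\int_K|\bar W|^4\lesssim\ell_1\ell_2\,|W|_{K'}^2\,|\en(W)^{\frac12}|_{K'}^2=O(\de^{-5}\de^2\de^6)=O(\de^3).
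\]
This proves \eqref{n1}. Together with \eqref{sizes}, it gives the last assertion of the theorem. As $y_\de=-\overline{|n|^2}/(2\de^2)$, it also follows that
\begin{equation}\label{y}
y_\de+\tfrac12u_\de^2\to0\quad\text{in }L^1_{loc}.
\end{equation}
Moreover $u_\de-v_\de-w_\de=\bar U_2/\de=:g$ satisfies $\|g\|_2\lesssim\de^{3/2}$ and $\|Jg\|_2\lesssim\ell_1Q/\de\sim\de^{-1/2}$. So it tends to zero in $H^{1/2}_{1,loc}$.

\step2{Compactness} By Lemma \ref{L2}, $v_\de$ is tight in $H^{1/2}_{1,loc}$ and $\psi_\de$ is tight in $C^0_{loc}$. We show that $w_\de$ is tight in $L^2_{loc}$, and hence, by \eqref{2d}, in $H^{1/2}_{1,loc}$.

Let $z$ be the mollification of $w_\de-\de\eta^2$ in $x_1$ at scale $\eps$. Then $\|w_\de-z\|_2\lesssim\eps+\de$. By \eqref{eta}, $\p_2z$ is the mollification of $\eta^0+\p_1(\eta^1-y_\de)$, and $\|y_\de\|_1\lesssim1$. So for fixed $\eps$ the first moments of $z,\p_1z,\p_2z,\p_1\p_2z$ are bounded. A local $L^1$ bound on these four functions is a local bound in $W^{1,1}\cap L^\infty$, which embeds compactly into $L^2$. Tightness follows.

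Next let $G_\de=h^{-1}\p_1\bar\phi_W$, the rescaled longitudinal stray field of $W$. The trace inequality $|k||\phi_W(k,z)|^2\le\int_\R|\nabla\phi_W(k,\cdot)|^2$ gives
\begin{equation}\label{trace}
\||\nabla'|^{\frac12}\bar\phi_W\|_2\lesssim\de^3,\qquad\text{and hence}\qquad\|J^{-\frac12}G_\de\|_2\lesssim1 .
\end{equation}
By \eqref{const}, \eqref{pt} and \eqref{2d},
\begin{equation}\label{GH}
\eta_\de(\ka)=(|\ka|_\de/\gamma)^{\frac12}H_\de(\ka),\qquad G_\de(\ka)=i\ka_1(\gamma/|\ka|_\de)^{\frac12}H_\de(\ka)+i\ka_1g(\ka),\qquad\|g\|_2\lesssim\de .
\end{equation}
The two multipliers of $H_\de$ are polynomially bounded. They converge locally uniformly to the symbols of $|\p_1|^{1/2}$ and $R|\p_1|^{1/2}$.

We pass to a subsequence along which all these fields converge jointly in law, together with their local norms. For $\xi_\de,F_\de,H_\de,G_\de$ we use the topology of $H^{-3}_{loc}$. By Skorokhod's theorem we may realize the convergence almost surely. Then, locally,
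\begin{equation}\label{conv}
u_\de\to u=v+w\text{ in }H_1^{\frac12},\quad w_\de\rightharpoonup w\text{ in }H_1^1,\quad H_\de\rightharpoonup H\text{ in }L^2,\quad G_\de\rightharpoonup G\text{ in }H_1^{-\frac12},
\end{equation}
and $\psi_\de\to\psi$ uniformly. Lemma \ref{L2} identifies $v,\psi,F$ as the fields built from the limiting white noise $\xi$. The limit is stationary, and $\|Jw\|_2+\|H\|_2\lesssim\si^2$ by Fatou's lemma.

From \eqref{y}, \eqref{GH} and the first inequality in \eqref{loc}, we obtain
\[
\p_2w-\p_1\tfrac12u^2=|\p_1|^{\frac12}H,\qquad G=R|\p_1|^{\frac12}H .
\]
On the plane we use here that $|\p_1|^{1/2}\chi$ and $R|\p_1|^{1/2}\chi$ lie in $L^1$ for every test function $\chi$. They can thus be approximated by test functions, with an error in \eqref{loc} that is uniform in $\de$.

\step3{Rotating the ground state: local terms} Fix $\varphi$ as in \eqref{adm}, and let $K$ contain its support. (On a fixed torus, $K$ is a period cell.) Let $\tilde m$ arise from $m$ by a rotation about $e_3$ through the angle $\vartheta=\de\varphi(x_1/\ell_1,x_2/\ell_2)$, and put $\mu=\tilde m-m$. Let $\Delta_\de(\varphi)$ be \eqref{Delta} evaluated on $u_\de,w_\de,G_\de,\psi_\de,F_\de$, and let $\rho_\de=\p_2\chi-u_\de\varphi-\frac12\varphi^2$. We claim that
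\begin{equation}\label{claim}
0\le\frac{E(\tilde m)-E(m)}{2\ell_1\ell_2}\le h\de^2\Delta_\de(\varphi)+o(\de^6).
\end{equation}
The first inequality is minimality. For the second we apply \eqref{exp} to $W$ and to $W+\mu$. All energies below are divided by $2\ell_1\ell_2$.

Since $|\vartheta|\lesssim\de$ and $|\nabla\vartheta|\lesssim\de^3$,
\[
|\mu-\vartheta e_2|\lesssim\de^2+\de|n|,\qquad|\nabla(\mu-\vartheta e_2)|\lesssim\de^4+\de^3|n|+\de|\nabla n| .
\]
Hence $|\en(\mu-\vartheta e_2)^{1/2}|_K=O(\de^{7/2})$, while $\en(\vartheta e_2)\lesssim\de^6$. By \eqref{rem}, the two remainders $\Rm$, which agree outside $K$, contribute $O(\de^{6+1/4})$.

In the terms with $\en$, $\Psi$, $F_\de$ and $M$ we may replace $\mu$ by $\vartheta e_2$ at a cost $O(\de^{6+1/2})$. For this we use \eqref{sizes}, the local bounds on $\psi_\de$ in $L^\infty$ and on $F_\de$ in $H_1^{-1}$, and $\|M\|_2\lesssim\de^5$. As $|\p_2\vartheta|\lesssim\de^4$, the terms containing $\p_2\vartheta$ are $O(\de^7)$. By Lemma \ref{L3} and \eqref{scales}, $\bar M_2/(h\de)\to\si^2b$. We thus obtain $h\de^2$ times all the terms of $\Delta_\de(\varphi)$ that do not contain $\rho_\de$.

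\step4{Rotating the ground state: the stray field} It remains to treat
\[
\St(W+\mu)-\St(W)=-2\int_\Omega\nabla\phi_W\cdot\mu+\St(\mu).
\]
We decompose
\[
\mu=\mu^0+\mu^1+(\mu-\bar\mu),\qquad\mu^0=(-\vartheta\bar n_2-\tfrac12\vartheta^2,\ \vartheta,\ 0).
\]
By \eqref{sizes}, $|\mu-\bar\mu|_K=O(\de^{7/2})$. So its stray-field energy is $O(\de^7)$, and its pairing with $\nabla\phi_W$ is $O(\de^{6+1/2})$.

The field $\mu^1=\bar\mu-\mu^0$ is in-plane and independent of $x_3$. Taylor expansion in $\vartheta$ gives
\[
|\mu^1|\lesssim\de^3+\de|\bar n_1|+\de^2|\bar n|,\qquad|\nabla\mu^1|\lesssim\de^5+\de^3|\bar n|+\de|\nabla\bar n_1|+\de^2|\nabla\bar n| .
\]
By \eqref{n1}, and because $n_1=W_1$, we get $|\mu^1|_K=O(\de^{5/2})$ and $|\nabla\mu^1|_K=O(\de^4)$. By \eqref{const}, its stray-field energy is at most $|\mu^1|_K|\nabla\mu^1|_K=O(\de^{6+1/2})$.

To estimate its pairing with $\nabla\phi_W$, split $\bar\phi_W=\phi^<+\phi^>$ at the frequency $|k|=\de^{3/2}$. By \eqref{trace}, $\|\nabla\phi^<\|_2\lesssim\de^{15/4}$ and $\|\phi^>\|_2\lesssim\de^{9/4}$. After an integration by parts, the pairing is bounded by
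\[
|\nabla\phi^<|_K|\mu^1|_K+C|\phi^>|_K|\nabla\mu^1|_K=O(\de^{6+1/4}).
\]

Finally, since $\varphi=c+\p_1\chi$, the field $\mu^0$ has the same divergence as $\de^2\rho_\de e_1$, and hence the same stray field. Therefore $-2\int\nabla\phi_W\cdot\mu^0$ contributes exactly $-2h\de^2\int G_\de\rho_\de$. By \eqref{Se1}, $\St(\mu^0)$ contributes at most $h\de^2\int(|\p_1|^{1/2}\rho_\de)^2$. This is $O(\de^6)$, so the cross terms in $\St(\mu)$ are $o(\de^6)$. In case ii) the last integral is taken on the torus. It differs from the one on $\R^2$ by $O(L_1^{-2})$, since the kernel of $|\p_1|$ decays quadratically. This proves \eqref{claim}.

\step5{Conclusion} By \eqref{conv}, $\rho_\de\to\rho$ strongly in $H_1^{1/2}$, and so $\Delta_\de(\varphi)\to\Delta(\varphi)$ almost surely. By \eqref{claim}, $\Delta(\varphi)\ge0$ almost surely. This holds simultaneously for a countable dense set of pairs $(c,\chi)$, and by continuity for all of them. So $u$ is a ripple, which proves ii).

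In case i), Lemma \ref{L6} below shows that $w\in\W$, and $E_{ren}(w+\varphi)-E_{ren}(w)=\Delta(\varphi)\ge0$. The functions \eqref{adm} are dense in $\W$ and $E_{ren}$ is continuous, so $w$ is a minimizer. By Lemma \ref{L6} it is the only one, and it is a measurable function of $\xi$. All subsequential limits thus have the same law. \qed

\subsection{Expansion of the energy. Proof of Proposition \ref{P}}\label{s:P}

\step1{The identity} The equation for $V$ gives $\B(V,n-n_1e_1)=Q\int\zeta\cdot n$. Since $V_1=0$ and $n_1=-\frac12|n|^2$,
\[
2\B(V,n_1e_1)=-2\int\p_1\Phi\,n_1=\int\p_1\Phi\,|n|^2 .
\]
Hence
\[
E(m)=\B(W)-\B(V)+\int\big(\p_1\Phi\,|n|^2-QA\cdot r(n)-QA\cdot f(e_1)\big).
\]
Put $\tilde r=r(V+W)-r(V)-2q(V,W)$, and collect the terms independent of $W$ in $E_0$. Then
\[
E(m)=E_0+\B(W)+\int\big(\p_1\Phi\,|W|^2-2X\cdot W-QA\cdot\tilde r\big).
\]
Since $\p_1\Phi=\p_1(\Psi+\Theta)$, this is \eqref{exp} with
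\[
\Rm=-2\Theta\,W\cdot\p_1W+2\en(\G Y,W)-Q\,\en(\G A,\tilde r).
\]

\step2{The remainder} All derivatives of $r$ are bounded, so Taylor's formula gives
\[
|\tilde r|\lesssim(|W|+|V|^2)|W|,\qquad|\nabla\tilde r|\lesssim(|W|+|V|^2)|\nabla W|+(|V|+|W|)|W||\nabla V| .
\]
Define
\begin{gather*}
Z_0=Qh^{-\frac12}\en(\G A)^{\frac12},\qquad Z_1=h^{-\frac12}|\Theta|+Z_0(1+h^{-\frac12}|\nabla V|),\\
Z_2=\en(\G Y)^{\frac12}+Z_0(h^{\frac12}|V|^2+|V||\nabla V|).
\end{gather*}
Then
\[
|\Rm|\lesssim(Z_1h^{\frac12}|W|+Z_2)\,\en(W)^{\frac12}.
\]
Since $Qh^{-1/2}\sim\si\de^{1/2}$, Lemmas \ref{L1} and \ref{L3} give $\|Z_0\|_p+\|Z_1\|_p\lesssim\si\de^{1/3}$ for all $p$, and $\|Z_2\|_2\lesssim\si^2\de^{10/3}$.

Where $Z_1\le\de^{1/4}$ we use $h^{1/2}|W|\le\en(W)^{1/2}$. Elsewhere we use $|W|\le2+|V|$. This gives
\[
Z_1h^{\frac12}|W|\le\de^{\frac14}\en(W)^{\frac12}+Z_3,\qquad Z_3:=\de^{-10}Z_1^{41}(2+|V|),
\]
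and $\|Z_3\|_2\lesssim\si^{41}\de^{11/3}$. By Young's inequality, \eqref{rem} holds with $\Xi=\de^{-1/2}(Z_2+Z_3)^2$, and $\av\Xi\lesssim\si^4\de^{37/6}$. \qed

\section{Estimates of the stochastic terms}\label{s:sto}

We suppress the components of $A$. Assumption (A2) enters through the following lemma.

\begin{lem}\label{L5}
For deterministic kernels $\mathsf K$, $j\ge2$ and $p<\infty$,
\begin{gather*}
\Big|\cum_j\Big(\int\mathsf KA\Big)\Big|\lesssim\|\mathsf K\|_{L^2}^2\min\{\|\mathsf K\|_{L^2},\|\mathsf K\|_{L^\infty}\}^{j-2},\qquad\E\Big|\int\mathsf KA\Big|^p\lesssim\|\mathsf K\|_{L^2}^p,\\
\Var\iint\mathsf K(x,y)A(x)A(y)\,dx\,dy\lesssim\|\mathsf K\|^2_{L^2(\Omega^2)} .
\end{gather*}
\end{lem}

\begin{proof}
By (A2), the $j$-th cumulant is bounded by $C\int|\mathsf K|\,(T|\mathsf K|)^{j-1}$, where $T$ has the kernel $e^{-|x-y|/C}$. The operator $T$ is bounded on $L^2$, on $L^\infty$, and from $L^2$ to $L^\infty$. This gives the first bound. The second follows from the moment--cumulant formula.

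The covariance of $A(x)A(y)$ and $A(\tilde x)A(\tilde y)$ consists of two products of covariances and a fourth cumulant. It is integrable in $(\tilde x,\tilde y)$, uniformly in $(x,y)$. Schur's test gives the third bound.
\end{proof}

The last two bounds hold also for $\xi_\de$ in the rescaled variables. For a field $X_1(x)=\int\mathsf K(x,y)A(y)\,dy$, we call $\sup_x\|\mathsf K(x,\cdot)\|_{L^2}$ its \emph{kernel norm}. It bounds all moments of $X_1$. If $X_1(k)=T_kA(k)$, its square is at most $|\T|^{-1}\sum_k\|T_k\|^2_{L^2(I)\to L^\infty(I)}$.

\subsection{The linear response. Proof of Lemma \ref{L1}}

By Lemma \ref{L4} and \eqref{sums}, the kernel norm of $V_0$ is $\lesssim Q\de^{-3/2}\sim\si\de$. The kernel norms of all the other fields in the table are $\lesssim Q$.

For $j=2,3$ we have $(h-d^2\Delta)V_j=Q\zeta_j+\p_j\Phi$ with Neumann conditions. So $U$ satisfies Neumann conditions and $\|(1-d^2\Delta)U\|_p\lesssim Q$. Let $\G_1=(1-d^2\Delta)^{-1}$. After even reflection, $\nabla\G_1$ is a convolution with an integrable kernel, so it is bounded on every $L^p$. Hence $\|\nabla U\|_p\lesssim Q$, and so $\|\nabla V\|_p\lesssim Q$.

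The Neumann eigenvalues of $-\Delta$ are $\lambda=|k|^2+(j\pi/2)^2$ with $j\ge0$. The normalized eigenfunctions are $\lesssim|\T|^{-1/2}$, and their gradients are $\lesssim(\lambda/|\T|)^{1/2}$. The squared kernel norm of $\G A$ is therefore
\[
\lesssim|\T|^{-1}\sum(h+\lambda)^{-2}\lesssim h^{-1}.
\]
For the gradient we write $\G=\G_1+(1-h)\G_1\G$. The field $\nabla\G_1A$ is bounded. The squared kernel norm of $\nabla\G_1\G A$ is
\[
\lesssim|\T|^{-1}\sum\lambda(1+\lambda)^{-2}(h+\lambda)^{-2}\lesssim\log\tfrac1\de .\qquad\qed
\]

\subsection{The singular product. Proof of Lemma \ref{L2}}

\step1{Multipliers} Let $N_\de=|\ka|_\de(1+|\ka|_\de^2)+\ka_2^2\ge N$. By \eqref{scales}, $\omega/h=N_\de/|\ka|_\de$, and
\begin{equation}\label{mult}
v_\de(\ka)=\si\frac{|\ka|_\de}{N_\de}1_{|\ka|_\de\le\ell_1}\xi_\de(\ka),\qquad\psi_\de(\ka)=\si\frac{i\ka_2}{N_\de}1_{\ka_1\ne0}1_{|\ka|_\de\le\ell_1}\xi_\de(\ka),
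\end{equation}
where $|\ka|_\de/N_\de=1$ at $\ka=0$. Up to a factor $C\si$, these multipliers are bounded by
\[
a_v=(1+|\ka_1|+|\ka_2|^{\frac23})^{-2}\qquad\text{and}\qquad a_\psi=N^{-\frac12}1_{\ka_1\ka_2\ne0}.
\]
Both are monotone in $|\ka_1|$ and $|\ka_2|$ on their supports. We may thus compare sums with integrals, uniformly in $L_1,L_2\ge1$, and find
\begin{equation}\label{line}
\frac1{L_2}\sum_{\ka_2}a_v^2\lesssim(1+|\ka_1|)^{-\frac52},\qquad\frac1{L_2}\sum_{\ka_2}\ka_1^2a_\psi^2\lesssim(1+|\ka_1|)^{\frac12}.
\end{equation}
In the same way, using $|\ka|^2\le N$ and $\int_{\R^2}(N^{-1}+N^{-7/8})<\infty$,
\[
\frac1{L_1L_2}\sum_\ka\Big((1+|\ka_1|)^{\frac54}a_v^2+(1+|\ka|^{\frac14})(a_v^2+a_\psi^2)\Big)\lesssim1 .
\]

\step2{Bounds} By Lemma \ref{L5}, the last estimate gives the bound on $J^{5/8}v_\de$. It also gives $\|v_\de\|_p+\|\psi_\de\|_p\lesssim\si$, and shows that the increments of $v_\de$ and $\psi_\de$ over a distance $\tau$ are $\lesssim\si\tau^{1/8}$ in $\|\cdot\|_p$. Kolmogorov's criterion yields the H\"older bound. In the direction $e_1$, the increments of $v_\de$ are $\lesssim\si\min\{1,\tau^{5/8}\}$. Hence
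\[
\||\p_1|^{\frac12}v_\de^2\|_2^2\sim\int_0^\infty\|v_\de^2(\cdot+\tau e_1)-v_\de^2\|_2^2\,\frac{d\tau}{\tau^2}\lesssim\si^4 .
\]
Each Fourier coefficient of $F_\de$ is a centered quadratic form in $\xi_\de$. By Lemma \ref{L5},
\[
\|J^{-1}F_\de\|_2^2\lesssim\frac{\si^4}{(L_1L_2)^2}\sum_{\ka,\tilde\ka}\frac{a_v^2(\ka)\,\tilde\ka_1^2a_\psi^2(\tilde\ka)}{(1+|\ka_1+\tilde\ka_1|)^2}.
\]
This is $\lesssim\si^4$, by \eqref{line} and $1+|\tilde\ka_1|\le(1+|\ka_1+\tilde\ka_1|)(1+|\ka_1|)$.

\step3{Convergence} For a test function $\chi$, the variable $\int\chi\xi_\de$ equals $\int\mathsf KA$ with $\|\mathsf K\|_{L^2}\lesssim1$ and $\|\mathsf K\|_{L^\infty}\lesssim(\ell_1\ell_2)^{-1/2}$. Its cumulants of order at least three tend to zero by Lemma \ref{L5}. Its variance tends to $\int\chi^2$ by (A2) and (A3). So $\xi_\de\to\xi$ in law, with convergence of moments.

When tested with $\chi$, the fields $v_\de$ and $\psi_\de$ are linear forms in $\xi_\de$, and $F_\de$ is a centered quadratic form. Since $|\ka_1|a_\psi\le1$, their kernels are bounded in Fourier space by multiples of
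\[
|\hat\chi|\,a_v,\qquad|\hat\chi|\,a_\psi,\qquad|\hat\chi(\ka+\tilde\ka)|\,a_v(\ka).
\]
These majorants are square summable, with uniformly small tails. For $L_1,L_2\to\infty$ they also have uniformly small mass near the coordinate axes. The kernels converge to those of $v,\psi,F$, pointwise on a fixed torus and locally uniformly off the axes otherwise.

By Lemma \ref{L5}, we may therefore replace the kernels by fixed test functions, or by finite sums of their tensor products. The error is arbitrarily small in mean square, uniformly as $\de\to0$. For such kernels, joint convergence follows from that of $\xi_\de$. \qed

\subsection{The other products. Proof of Lemma \ref{L3}}

\step1{Fluctuations} The field $Y$ is the centered version of
\begin{equation}\label{Y}
V\p_1\Theta+U\p_1\Psi-QA\cdot q(V,\cdot).
\end{equation}
Suppose that $X_1$ has kernel norm $c_1$, and that $X_2=TA$ with $\|T\|_{L^2\to L^2}=c_2$. Then $\int\chi X_1X_2$ is a quadratic form in $A$ whose kernel has $L^2$-norm at most $c_1c_2\|\chi\|_{L^2}$.

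By Lemma \ref{L4}, the three terms of \eqref{Y} have, up to constants, $(c_1,c_2)=(\si\de,Q)$, $(Q,Q/\de)$ and $(\si\de,Q)$. In each case $c_1c_2\lesssim\si^2\de^{7/2}$. By Lemma \ref{L5},
\[
\E\Big|\int\chi Y\Big|^2\lesssim\si^4\de^7\|\chi\|_{L^2}^2 .
\]
By H\"older's inequality we also have $\|Y\|_2^2\lesssim\si^4\de^7$. We expand $Y$ in Neumann eigenfunctions. For those with $j=0$ and $|k|\le1$ we use the first bound and \eqref{sums}. All others have eigenvalue $\lambda\ge1$, and we use the second bound. This gives
\[
\av{\en(\G Y)}=\av{Y\cdot\G Y}\lesssim\si^4\de^7\log\tfrac1\de .
\]

\step2{The mean} Let $\hat C(k)$ be the Fourier transform in $x'$ of the covariance of $A$, a kernel on $I^2$. By (A2) it is uniformly bounded and uniformly Lipschitz in $k$. By (A3) it converges in $L^2(I^2)$, uniformly in $k$. By stationarity,
\[
M=\frac{Q^2}{|\T|}\sum_kM_k,
\]
where $M_k$ is a linear function of $\hat C(k)$ whose coefficients are built from the inverse of $\B_k$ and from \eqref{pot}.

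For $|k|>1$, Lemma \ref{L4} gives $\|M_k\|_{L^2(I)}\lesssim|k|^{-3/2}|\T|\,\E\|A(k)\|_{L^2(I)}^2$. Since $\sum_k\E\|A(k)\|^2_{L^2(I)}\le2$, the modes with $|k|>1/\eps$ contribute $O(\eps^{3/2})$ to $Q^{-2}M$.

For $|k|\le1$, the terms of \eqref{Y} contribute $O(\omega^{-1})$ to $M_k$, again by Lemma \ref{L4}. The remaining term $-V_0\p_1\Psi\,e_2$ of $X$ contributes
\[
\frac{k_1k_2}{|k|\omega^2}\,\hat c(k)\,e_2,
\]
where $\hat c$ is the spectral density of $\bar\zeta_2$. If $\hat c(k)$ is replaced by $\hat c(0)$, this expression is odd in $k_2$ and sums to zero. The difference is $\lesssim|k|^2/\omega^2\lesssim\omega^{-1}$. By \eqref{sums}, the modes with $|k|\le\eps$ thus contribute $O((\eps+\de^2)^{1/3})$ to $Q^{-2}M$. Taking $\eps=1$ in both estimates gives $\|M\|_2\lesssim Q^2$.

On $\{\eps\le|k|\le1/\eps\}$ the forms $\B_k$ are uniformly coercive and depend continuously on $(k,h)$, up to $h=0$. So $M_k$ converges uniformly there to a continuous function, and the Riemann sums converge. Letting $\eps\to0$ completes the proof. \qed

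\section{Appendix: the limit functional on a torus}

\begin{lem}\label{L6}
Let $\Lambda$ be a torus.
\begin{enumerate}
\item[a)] Almost surely, $E_{ren}$ is continuous on $\W$.
\item[b)] Almost surely, every $w\in H_1^1$ with $\eta\in|\p_1|^{1/2}L^2$ belongs to $\W$.
\item[c)] If $E_{ren}$ almost surely has a minimizer, then it is almost surely unique and a measurable function of $\xi$.
\end{enumerate}
\end{lem}

Part a) is in the spirit of \cite{IORT}. Part c) is the standard consequence of concavity in a Gaussian random field, see for instance \cite{AW}.

\begin{proof}
Norms without subscript are $L^2$-norms in $x_1$ at fixed $x_2$. Let $\mathcal X=L^4_{x_2}(L^\infty\cap H^{1/2})_{x_1}$. Multiplication is continuous from $\mathcal X\times\mathcal X$ to $H_1^{1/2}$, and interpolation in $x_1$ gives
\begin{equation}\label{X}
\|w\|_{\mathcal X}^2\lesssim\sup_{x_2}\|w\|\;\|w\|_{H_1^1}.
\end{equation}
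By Lemma \ref{L2} and Gaussianity, almost surely $v$ and $\psi$ are continuous, $v\in\mathcal X$ and $F\in H_1^{-1}$.

a) We have $\frac{d}{dx_2}\|w\|^2\le2\||\p_1|^{1/2}w\|\,\||\p_1|^{-1/2}\p_2w\|$. So the norm of $\W$ controls $\sup_{x_2}\|w\|$, and $\W$ embeds into $\mathcal X$. Continuity follows.

b) Write $\p_2w=|\p_1|^{1/2}H+w\p_1w+\p_1(vw+\frac12v^2)$, and let $w^\eps$ be a mollification of $w$ in $x_1$. Test the mollified equation with $w^\eps$, and use $\|w\p_1w\|\lesssim\|Jw\|^2$. This gives
\[
\frac d{dx_2}\sqrt{1+\|w^\eps\|^2}\lesssim_v1+\|H\|^2+\|Jw\|^2,
\]
uniformly in $\eps$. The right-hand side is integrable in $x_2$, so $\sup_{x_2}\|w\|<\infty$. By \eqref{X}, $u^2\in H_1^{1/2}$, and hence $\p_2w=\eta+\frac12\p_1u^2\in|\p_1|^{1/2}L^2$.

c) Let $g\in\W$ be a real Fourier mode, and let $v_g,\psi_g$ be defined like $v,\psi$ with $g$ in place of $\xi$. Then
\[
(1-\p_1^2)v_g-\p_2\psi_g=\si g,\qquad\p_2v_g=|\p_1|\psi_g .
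\]
The shift $\xi\mapsto\xi+\tau g$ adds $\tau v_g$ to $v$ and $\tau\psi_g$ to $\psi$. It adds $\tau(v_g\p_1\psi+v\p_1\psi_g)+\tau^2v_g\p_1\psi_g$ to $F$. Expanding, we find
\[
E_{ren}^{\xi+\tau g}(w-\tau v_g)=E_{ren}^\xi(w)-2\si\tau\int gw+c(\xi,\tau),
\]
with $c(\xi,\tau)$ independent of $w$. Consider the concave function
\[
\iota_\xi(\tau)=\inf_{w\in\W}\Big\{E_{ren}^\xi(w)-2\si\tau\int gw\Big\},
\]
which is measurable in $\xi$ by a). The identity shows that $\iota_{\xi+\tau g}$ and $\iota_\xi(\tau+\cdot)$ differ by an affine function.

The laws of $\xi$ and $\xi+\tau g$ are equivalent. So, almost surely, $\iota_\xi$ is finite for almost every $\tau$. By concavity it is then finite everywhere and differentiable almost everywhere. By Fubini's theorem and the same equivalence, it is almost surely differentiable at $\tau=0$. Every minimizer then satisfies $-2\si\int gw=\iota_\xi'(0)$. As $g$ runs through the countably many modes, this determines $w$.
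\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} M.~Aizenman, J.~Wehr, Rounding effects of quenched randomness on first-order phase transitions, \emph{Comm. Math. Phys.} 130 (1990).
\bibitem{COS} R.~Cantero-\'Alvarez, F.~Otto, J.~Steiner, The concertina pattern: a bifurcation in ferromagnetic thin films, \emph{J. Nonlinear Sci.} 17 (2007).
\bibitem{DD} G.~Da Prato, A.~Debussche, Strong solutions to the stochastic quantization equations, \emph{Ann. Probab.} 31 (2003).
\bibitem{DDI} E.~Davoli, L.~D'Elia, J.~Ingmanns, Stochastic homogenization of micromagnetic energies and emergence of magnetic skyrmions, arXiv:2306.05151.
\bibitem{GH} M.~Gubinelli, M.~Hofmanov\'a, Global solutions to elliptic and parabolic $\Phi^4$ models in Euclidean space, \emph{Comm. Math. Phys.} 368 (2019).
\bibitem{HQ} M.~Hairer, J.~Quastel, A class of growth models rescaling to KPZ, \emph{Forum Math. Pi} 6 (2018).
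\bibitem{HS} M.~Hairer, H.~Shen, A central limit theorem for the KPZ equation, \emph{Ann. Probab.} 45 (2017).
\bibitem{Har} K.~J.~Harte, Theory of magnetization ripple in ferromagnetic films, \emph{J. Appl. Phys.} 39 (1968).
\bibitem{Hof} H.~Hoffmann, Theory of magnetization ripple, \emph{IEEE Trans. Magn.} 4 (1968).
\bibitem{IO} R.~Ignat, F.~Otto, The magnetization ripple: a nonlocal stochastic PDE perspective, \emph{J. Math. Pures Appl.} 130 (2019); arXiv:1709.01374.
\bibitem{IORT} R.~Ignat, F.~Otto, T.~Ried, P.~Tsatsoulis, Variational methods for a singular SPDE yielding the universality of the magnetization ripple, \emph{Comm. Pure Appl. Math.} 76 (2023); arXiv:2010.13123.
\bibitem{SSWMO} J.~Steiner, R.~Sch\"afer, H.~Wieczoreck, J.~McCord, F.~Otto, Formation and coarsening of the concertina magnetization pattern in elongated thin-film elements, \emph{Phys. Rev. B} 85 (2012); arXiv:1106.3573.
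\end{thebibliography}

\end{document}
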